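\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Geroch Conjecture for Stationary Metrics]{The Geroch Conjecture for Stationary Random Metrics on Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Geroch conjecture, now a theorem, says that a periodic metric of non-negative scalar curvature on $\R^n$ is flat. We show that this remains true in every dimension for random metrics with translation invariant law, provided that the mean volume is finite and the coordinate functions have finite mean $p$-energy for some $p>n$. The threshold cannot be lowered: for $n\geq3$ we construct a complete stationary metric of scalar curvature at least $1$ for which these means are finite for every $p<n$.
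\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We call a random smooth Riemannian metric $g$ on $\R^n$ \emph{stationary} if its law is invariant under translations. Let $|dx|$ be the operator norm of the differential of the identity map from $(\R^n,g)$ to Euclidean space, and set
\begin{equation}
e_p=(1+|dx|)^p\sqrt{\det g},\qquad \En_p=\E\,[e_p(0)].
\end{equation}
Thus $\En_p<\infty$ means that the volume and the $p$-energy of the coordinate functions have finite mean on a unit cube. Our main result is the following.

\begin{thm}\label{rigidity}
Let $g$ be a stationary metric on $\R^n$, $n\geq2$, such that
\begin{enumerate}
\item $R_g\geq0$ almost surely,
\item $\En_p<\infty$ for some $p>n$.
\end{enumerate}
Then $(\R^n,g)$ is almost surely isometric to Euclidean space.
\end{thm}

We assume neither completeness, nor uniform ellipticity, nor any bound on derivatives of $g$, nor any mixing. The second hypothesis cannot be dropped, and $n$ is the critical exponent in it.

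\begin{thm}\label{example}
For every $n\geq3$ there is an ergodic stationary metric on $\R^n$ which is almost surely complete, has $R_g\geq1$, and satisfies $\En_p<\infty$ for all $0\leq p<n$.
\end{thm}

We leave the borderline case $p=n$ open.

Geroch \cite{Ger} asked whether the Euclidean metric has non-flat compactly supported perturbations with $R\geq0$. Schoen and Yau \cite{SY} (for $n\leq7$) and Gromov and Lawson \cite{GL80,GL83} answered this by proving that every periodic metric with $R\geq0$ is flat. A periodic metric becomes stationary after a uniform random shift, so theorem \ref{rigidity} contains their result. Other stationary metrics are the quasi-periodic ones, with a random phase, and the metrics of Riemannian first-passage percolation \cite{LW}. Stationarity is also the usual meaning of statistical homogeneity in cosmology. Maximal initial data $(g,k)$ with energy density $\varrho\geq0$ satisfy $R_g=16\pi\varrho+|k|^2$. If $g$ is stationary and $\En_p<\infty$ for some $p>n$, theorem \ref{rigidity} therefore forces $g$ to be flat and $\varrho$ and $k$ to vanish.

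To our knowledge the stationary problem has not been treated before. The obstructions for hypereuclidean manifolds \cite{GL83} and the cube inequality \cite{Gro,WXY,BZ} produce \emph{one point} of a large region at which $R$ is small. This does not suffice here. A stationary metric with $R>0$ would typically have $\inf R=0$, and every large ball would contain exceptional regions with small $R$ and badly degenerate geometry. For the same reason the theorems of Connes \cite{Con} and Zhang \cite{Zha} on foliations of compact manifolds do not apply.

The exponent $n$ has a simple heuristic explanation. A neck of unit size which encloses a Euclidean cube of side $L$ has $|dx|\sim L$. One such neck per cube contributes about $L^{p-n}$ to $\En_p$. So there is room for necks at all dyadic scales exactly when $p<n$.

To prove theorem \ref{rigidity} we show that scalar curvature must be small on a set of definite size. This is a deterministic statement, which needs no spin structure and no completeness.

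\begin{thm}\label{lp}
For $p>n\geq2$ there is a constant $C=C(n,p)$ with the following property. Let $(M^n,g)$ be an oriented Riemannian manifold without boundary and let $f:M\to\R^n$ be a smooth proper map of non-zero degree. Let $P\geq0$ be a lower semicontinuous function such that
\begin{equation}\label{form}
\int_M 4|\nabla u|^2+R_gu^2\,dV\geq\int_M Pu^2\,dV\qquad\text{for all }u\in C_c^\infty(M).
\end{equation}
Then for every $r>0$
\begin{equation}
\int_{\{|f|<2r\}\cap\{r^2P\leq C(1+|df|)^4\}}(1+|df|)^p\,dV\geq\frac{r^n}{C}.
\end{equation}
\end{thm}

The proof is a dimension descent in the manner of Schoen and Yau, using Gromov's $\mu$-bubbles \cite{Gro}. Its scheme is taken from the degree estimate in OpenAI's work on simplicial volume \cite{OAI}, which is the closest earlier result. There one slices by an ordered family of $\mu$-bubbles, plays their normal speed off against the coarea formula, and moves the remaining map away from its target near the singular set. The use of potentials which blow up along the singular set goes back to \cite{BHHSZ,BW}. We need a form of the estimate in which $|df|$ enters only through a power close to $n$, and we prove it in full.

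The paper is organized as follows. Sections \ref{s-not} and \ref{s-pre} collect notation and known results. In section \ref{s-deg} we prove theorem \ref{lp}. In section \ref{s-rig} we deduce that a metric as in theorem \ref{rigidity} is Ricci-flat, then that it is complete, and finally that it is flat. Section \ref{s-ex} contains the proof of theorem \ref{example}.

\section{Notation}\label{s-not}
We write $B_r$ for the Euclidean ball of radius $r$ about the origin and $B_g(y,r)$ for a geodesic ball. The Riemannian measure is $dV$, or $dA$ on a hypersurface, and $a_+=\max(a,0)$.

For a linear map $L$ from an $m$-dimensional Euclidean space to $\R^m$, we denote by $|L|$ the operator norm and by
$$\norm{L}=\max\Big\{\sum_i (Lv_i)_i:\ v_1,\dots,v_m\text{ orthonormal}\Big\}$$
the trace norm. The two norms agree on maps of rank one. Write $F=(F_1,F')$ for a map from an $m$-manifold to $\R\times\R^{m-1}$. On a hypersurface $N$ with unit normal $\nu$ the definition gives
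\begin{equation}\label{trace}
\partial_\nu F_1+\norm{d(F'|_N)}\leq\norm{dF}.
\end{equation}

For each integer $k\geq2$ we fix a smooth non-decreasing function $\beta_k$ on $[0,2)$ with $\beta_k=1$ on $[0,1]$ and $\beta_k(s)=(2-s)^{-k}$ near $2$. It satisfies $\beta_k'\leq C\beta_k^{1+1/k}$.

\section{Preliminaries}\label{s-pre}
\subsection{Stationary metrics}
The space of metrics carries the Borel structure of the $C^\infty_{loc}$ topology. Conditioning on a translation invariant event of positive probability preserves stationarity and the finiteness of $\En_p$.

Let $\Theta\geq0$ be a continuous function on $\R^n$ which depends measurably and equivariantly on $g$, with $\E[\Theta(0)]<\infty$. By the ergodic theorem \cite{Wie}, $\fint_{B_r}\Theta\,dx$ converges almost surely, as $r\to\infty$, to the conditional expectation of $\Theta(0)$ with respect to the invariant events. The limit is finite. It is almost surely positive on the event $\Theta\not\equiv0$, because on the invariant event where it vanishes, $\Theta$ almost surely vanishes at all rational points.

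\subsection{Weighted scalar curvature}
For a smooth function $w$ on $(M^m,g)$ put $\Delta_w=\Delta+\langle\nabla w,\nabla\,\cdot\,\rangle$ and, following Perelman \cite{Per},
$$S=S(w)=R-2\Delta w-|\nabla w|^2.$$
Then
\begin{equation}\label{change}
S(w+v)=S(w)-2\Delta_wv-|\nabla v|^2.
\end{equation}
Let $N$ be a hypersurface with unit normal $\nu$ and second fundamental form $A=\nabla\nu$. Set
$$H_w=\tr A+\partial_\nu w,\qquad J=|A|^2+\Ric(\nu,\nu)-\nabla^2w(\nu,\nu).$$
Under a normal variation of speed $\phi$, the derivative of $H_w$ is $-\Delta^N_w\phi-J\phi$. The Gauss equation and the identity $\Delta w=\Delta^Nw+(\tr A)\partial_\nu w+\nabla^2w(\nu,\nu)$ show that the weighted scalar curvature of $N$ is
\begin{equation}\label{gauss}
S_N(w)=S(w)+H_w^2+|A|^2-2J.
\end{equation}

\subsection{$\mu$-bubbles}\label{bubbles}
Let $K\subset M^m$ be a compact smooth domain with interior $K^\circ$, and let $h\in C^\infty(K)$. The functional
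\begin{equation}\label{functional}
\mathcal{A}_h(\Omega)=\int_{\partial^*\Omega\cap K^\circ}e^w\,dA+\int_\Omega he^w\,dV
\end{equation}
has a minimizer among the sets $\Omega\subset K$ of finite perimeter. For $m\geq2$ the first term is the perimeter in a conformal metric. We use two facts from the interior regularity theory of almost minimizing boundaries (see \cite[Part III]{Mag} and \cite{Mor}). Both are elementary for $m=1$.
\begin{enumerate}[(i)]
\item After changing $\Omega$ on a null set, $\partial\Omega\cap K^\circ$ is the disjoint union of a smooth embedded hypersurface of finite area and a relatively closed singular set. The singular set is empty for $m\leq7$ and has Hausdorff dimension at most $m-8$ otherwise. On the smooth part $H_w=-h$ for the outer normal.
\item Suppose that $h_j\to h$ smoothly and that minimizers $\Omega_j$ of $\mathcal{A}_{h_j}$ converge to $\Omega$ in $L^1$. Then near any compact subset of the smooth part, $\partial\Omega_j$ is eventually a normal graph, and the graph functions tend to zero smoothly.
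\end{enumerate}

\section{Integral bounds for maps of non-zero degree}\label{s-deg}
A \emph{configuration} of dimension $m$ consists of an oriented Riemannian $m$-manifold $M$ without boundary, smooth functions $w$ and $\psi>0$ on $M$, a relatively compact open set $X\subset M$, and a smooth proper map $F:X\to\R^m$ of non-zero degree such that, for some constant $C$,
\begin{equation}\label{tame}
\norm{dF}\leq C(1+|F|)^{7/4}.
\end{equation}
The manifolds may be disconnected. On $X$ we define
\begin{equation}\label{U}
U=2\norm{dF}-\tfrac12|F|^2-S(w)+m\big(\psi^2+2|d\psi|\big),\qquad G=\psi^{-m}U_+^m.
\end{equation}
By (\ref{tame}) the continuous function $G$ has compact support. We will obtain theorem \ref{lp} from the following inequality.

\begin{thm}\label{degree}
Every configuration of dimension $m\geq1$ satisfies $\int_XG\,dV\geq1$.
\end{thm}

The proof is by induction on $m$. We first construct a monotone family of hypersurfaces and compare $G$ with its analogue on each of them. We then show that the inductive hypothesis applies to these hypersurfaces although they may be singular.

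\subsection{A monotone family of hypersurfaces}
Fix a configuration and a number $T\geq3$ which is large in terms of it. In this subsection the constants $c,C>0$ depend only on the configuration. Choose a compact smooth domain $K\subset X$ whose interior contains $\{|F|\leq5T\}$. For each $q\in(0,1)$ let $\Omega_q$ minimize (\ref{functional}) with
$$h=h_q=F_1-q\psi.$$

\begin{lem}\label{location}
Let $|F(y)|\leq4T$. If $F_1(y)\geq T$, then a neighborhood of $y$ is disjoint from $\Omega_q$. If $F_1(y)\leq-T$, then a neighborhood of $y$ is contained in $\Omega_q$.
\end{lem}
\begin{proof}
Passing to the complement exchanges the two statements, so let $F_1(y)\geq T$. Put $\rho=T^{-7/8}$. On the compact set $\{|F|\leq5T\}$ we have $|dF|\leq CT^{7/4}$. Hence $B_g(y,\rho)$ lies in this set and $|F-F(y)|\leq CT^{7/8}$ on it. In particular $h_q\geq T/2$ there.

For $s\leq\rho$ let $v(s)$ and $a(s)$ be the weighted volume and perimeter of $\Omega_q$ inside $B_g(y,s)$. Comparison with $\Omega_q\setminus B_g(y,s)$ gives
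$$a(s)+\tfrac T2v(s)\leq v'(s)\qquad\text{for almost every }s.$$
Suppose that $v(\rho/2)>0$. Since $\overline X$ is compact, the isoperimetric inequality gives $cv^{(m-1)/m}\leq a+v'\leq2v'$ on $[\rho/2,\rho]$. Thus $v(3\rho/4)\geq c\rho^m$. From $v'\geq Tv/2$ we then get $v(\rho)\geq ce^{T\rho/8}\rho^m$. As $T\rho=T^{1/8}$ and $v(\rho)\leq C\rho^m$, this is impossible for large $T$.
\end{proof}

If $q<q'$, submodularity of the perimeter gives
$$\mathcal{A}_{h_q}(\Omega_q\cap\Omega_{q'})+\mathcal{A}_{h_{q'}}(\Omega_q\cup\Omega_{q'})\leq\mathcal{A}_{h_q}(\Omega_q)+\mathcal{A}_{h_{q'}}(\Omega_{q'})-(q'-q)\int_{\Omega_q\setminus\Omega_{q'}}\psi e^w\,dV.$$
Therefore $\Omega_q\subset\Omega_{q'}$ up to a null set. So $\Vol(\Omega_q)$ and
$$I(q)=\int_{\Omega_q}G\,dV$$
are non-decreasing in $q$. We fix a value of $q$ at which both are differentiable, and let $\hat N$ be the smooth part of $\partial\Omega_q\cap K^\circ$.

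\begin{lem}\label{lapse}
There is a smooth function $\phi>0$ on $\hat N$ such that
\begin{equation}\label{coarea}
\int_{\hat N}\phi\,G\,dA\leq I'(q)
\end{equation}
and
\begin{equation}\label{slice}
S_{\hat N}(w+\log\phi)\geq\Sigma+|\nabla\log\phi|^2,\qquad\text{where}\quad\Sigma=S(w)+h_q^2-2\partial_\nu h_q+\frac{2\psi}{\phi}.
\end{equation}
\end{lem}
\begin{proof}
As $q'\downarrow q$ we have $\Vol(\Omega_{q'}\setminus\Omega_q)=O(q'-q)$. Over compact subsets of $\hat N$, the boundary of $\Omega_{q'}$ is therefore the graph of a function $v_{q'}\geq0$ which tends to zero smoothly. The quotients $u_{q'}=v_{q'}/(q'-q)$ are bounded in $L^1_{loc}$.

Subtracting the equations of the two hypersurfaces shows that $u_{q'}$ solves a linear elliptic equation. Its coefficients and right hand side converge smoothly to those of
\begin{equation}\label{jacobi}
-\Delta_w^{\hat N}\phi-J\phi+(\partial_\nu h_q)\phi=\psi.
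\end{equation}
By interior estimates, a subsequence of $u_{q'}$ converges in $C^\infty_{loc}(\hat N)$ to a solution $\phi\geq0$ of (\ref{jacobi}). At a zero of $\phi$ the left hand side would be non-positive, so $\phi>0$.

The region between a compact subset of $\hat N$ and the graph over it lies in $\Omega_{q'}\setminus\Omega_q$. Integrating $G$ over this region, dividing by $q'-q$ and exhausting $\hat N$ gives (\ref{coarea}). Finally, (\ref{change}) gives
$$S_{\hat N}(w+\log\phi)=S_{\hat N}(w)-2\phi^{-1}\Delta^{\hat N}_w\phi+|\nabla\log\phi|^2.$$
Inserting (\ref{gauss}), (\ref{jacobi}) and $H_w=-h_q$ proves (\ref{slice}).
\end{proof}

Consider the compact set and its regular and singular parts
$$Y=\partial\Omega_q\cap\{|F_1|\leq T,\ |F'|\leq2T\},\qquad N=Y\cap\hat N\cap\{|F'|<2T\},\qquad Z=Y\setminus\hat N.$$
By lemma \ref{location} we have $|F_1|<T$ on $Y$, so $N$ is open in $\hat N$. Define
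$$E=\beta_4(|F'|/T)\,F':N\to\R^{m-1}.$$
For a map $\Phi$ to $\R^{m-1}$ and a function $\sigma$, both defined on an open part of $N$, we write
$$U_N(\Phi,\sigma)=2\norm{d\Phi}-\tfrac12|\Phi|^2-\sigma+(m-1)\big(\psi^2+2|d(\psi|_N)|\big).$$

\begin{lem}\label{compare}
The following hold on $N$.
\begin{enumerate}[(i)]
\item If $\omega$ is an $(m-1)$-form of integral one with compact support in $B_T\subset\R^{m-1}$, then $\int_NE^*\omega=\deg F$.
\item Where $|F'|\leq T$ we have $U_N(E,\Sigma)\leq U-2\psi/\phi$. Where $|F'|\geq T$ we have $U_N(E,\Sigma)<0$.
\item The map $E$ satisfies a bound of the form (\ref{tame}).
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\zeta$ be a smooth function with compact support in $(-2T,2T)$ and $\zeta=1$ on $[-T,T]$. Apply the Gauss--Green theorem to $\Omega_q$ and the form $\zeta(F_1)F'^*\omega$, which has compact support in $K^\circ$. By lemma \ref{location} the result is
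$$\int_NE^*\omega=\int_{\{F_1<0\}}\zeta'(F_1)\,dF_1\wedge F'^*\omega=\deg F.$$

(ii), (iii) Where $|F'|\leq T$ we have $E=F'$. The claim then follows from (\ref{trace}) and
$$h_q^2\geq\tfrac12F_1^2-\psi^2,\qquad\partial_\nu h_q\leq\partial_\nu F_1+|d\psi|.$$
Where $|F'|\geq T$ we have $|E|\geq\beta_4T\geq T$ and $|F|\leq3T$. Hence
$$\norm{dE}\leq C\beta_4^{5/4}T^{7/4}\leq C|E|^{7/4},\qquad\Sigma\geq-CT^{7/4}.$$
This proves (iii). It also gives $U_N(E,\Sigma)\leq C|E|^{7/4}-\frac12|E|^2$, which is negative for large $T$.
\end{proof}

\subsection{The singular set}
From now on constants may also depend on $T$ and $K$. In particular $\Sigma\geq-C$ on $N$.

\begin{lem}\label{singular}
Let $m\geq2$ and assume theorem \ref{degree} in dimension $m-1$. Then
\begin{equation}\label{lower}
\int_N\psi^{1-m}\,U_N(E,\Sigma)_+^{m-1}\,dA\geq1.
\end{equation}
\end{lem}
\begin{proof}
If $Z=\emptyset$, then $N$ is relatively compact in $\hat N$ and $E$ is proper. By lemma \ref{compare}, the data $\hat N$, $w+\log\phi$, $\psi$, $N$, $E$ form a configuration, and (\ref{lower}) follows from (\ref{slice}). We may thus assume that $Z\neq\emptyset$, so that $m\geq8$.

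The set $F'(Z)\subset\R^{m-1}$ is compact and has measure zero. Choose $z\notin F'(Z)$ with $|z|<1$, and $0<\delta<1$ smaller than the distance from $z$ to $F'(Z)$. Then
$$N_\delta=\{x\in N:|E(x)-z|\leq\delta\}$$
is compact. We will multiply $E-z$ by a function which blows up near $Z$, and pay for this by a change of weight.

\emph{Step 1: the weight.} Embed a neighborhood of $K$ isometrically in a Euclidean space. Distances and balls in this proof refer to that space. The mean curvature vector $\vec H$ of $\hat N$ in it is bounded, since $H_w=-h_q$. Put
$$b=m-\tfrac{15}2,\qquad a=b+4.$$
For $y\in Z$ and $\rho=|x-y|$ we have on $\hat N$
$$\Delta\rho^{-a}=-a\rho^{-a-2}\big(m-1-(a+2)|\nabla\rho|^2+\langle x-y,\vec H\rangle\big).$$
Since $m-1-(a+2)=\frac12$, it follows that $\Delta_w\rho^{-a}\leq-a\rho^{-a-2}(\frac12-C\rho)\leq C\rho^{-a}$.

The $b$-dimensional Hausdorff measure of $Z$ vanishes. Given $\eta>0$, we can therefore cover $Z$ by finitely many open balls $B(y_j,r_j)$ with $y_j\in Z$ and $\sum r_j^b\leq\eta$. For small $\eta$ the balls $B(y_j,2r_j)$ are disjoint from $N_\delta$. Set
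$$\Psi=1+\sum_jr_j^b|x-y_j|^{-a},\qquad\tilde w=w+\log\phi+\tfrac12\log\Psi.$$
These functions are smooth on $\hat N$, and $\Delta_w\Psi\leq C\Psi$. Here and below, constants are independent of $\eta$ and of the cover. From (\ref{change}) and (\ref{slice}) we get
\begin{align}
S_{\hat N}(\tilde w)&\geq\Sigma+|\nabla\log\phi|^2-\langle\nabla\log\phi,\nabla\log\Psi\rangle-\frac{\Delta_w\Psi}{\Psi}+\tfrac34|\nabla\log\Psi|^2\notag\\
&\geq\Sigma-\frac{\Delta_w\Psi}{\Psi}+\tfrac12|\nabla\log\Psi|^2=:\tilde\Sigma.\label{gain}
\end{align}

\emph{Step 2: the map.} Fix a smooth function $\kappa\geq0$ on $(1,\infty)$ which equals $(s-1)^{-4}$ near $1$ and vanishes on $[2,\infty)$. Then $|\kappa'|\leq C(1+\kappa)^{5/4}$. On $X'=N\setminus\bigcup_j\overline{B(y_j,r_j)}$ define
$$\kappa_j=\kappa\Big(\frac{|x-y_j|}{r_j}\Big),\qquad\Xi=\Psi+\sum_jr_j^{-4}\kappa_j,\qquad\Lambda=\Xi^{1/3},\qquad\tilde F=\Lambda\,(E-z).$$
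On $B(y_j,2r_j)$ the $j$-th term of $\Psi$ is at least $2^{-a}r_j^{-4}$. Summing over those $j$ with $x\in B(y_j,2r_j)$, we obtain
$$|\nabla(\Xi-\Psi)|\leq C\sum\big(r_j^{-4}(1+\kappa_j)\big)^{5/4}\leq C\Big(\sum r_j^{-4}(1+\kappa_j)\Big)^{5/4}\leq C\,\Xi^{5/4}.$$
Hence $|\nabla\log\Lambda|\leq\frac13|\nabla\log\Psi|+C\Lambda^{3/4}$. Outside $N_\delta$ we have $1\leq\Lambda\leq|\tilde F|/\delta$, and $\norm{dE}\leq C_\delta|E-z|^{7/4}$ by lemma \ref{compare}. Therefore
\begin{equation}\label{dF}
\norm{d\tilde F}\leq\Lambda\norm{dE}+|\tilde F||\nabla\log\Lambda|\leq C_\delta|\tilde F|^{7/4}+\tfrac13|\tilde F||\nabla\log\Psi|\quad\text{on }X'\setminus N_\delta.
\end{equation}

The set $X'$ is relatively compact in $\hat N$. At each of its boundary points $|E|$ or $\Lambda$ tends to infinity, so $\tilde F$ is proper. For a fixed cover $|\nabla\log\Psi|$ is bounded on $X'$, so (\ref{dF}) gives a bound of the form (\ref{tame}). The maps $\tilde F$ and $E-z$ differ by a positive factor. They thus have the same zeros and the same degree at $0$, which is $\deg F$ by lemma \ref{compare}. We have constructed a configuration of dimension $m-1$. The inductive hypothesis and (\ref{gain}) give
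\begin{equation}\label{approx}
\int_{X'}\psi^{1-m}\,U_N(\tilde F,\tilde\Sigma)_+^{m-1}\,dA\geq1.
\end{equation}

\emph{Step 3: the limit.} By (\ref{dF}), outside $N_\delta$ we have
\begin{align*}
U_N(\tilde F,\tilde\Sigma)&\leq C+2C_\delta|\tilde F|^{7/4}-\tfrac12|\tilde F|^2+\tfrac23|\tilde F||\nabla\log\Psi|-\tfrac12|\nabla\log\Psi|^2\\
&\leq C+2C_\delta|\tilde F|^{7/4}-\tfrac5{18}|\tilde F|^2.
\end{align*}
This is bounded above independently of $\eta$. As $\eta\to0$, any compact subset of $N$ eventually lies in $X'$, and on it $\Psi$ and $\Lambda$ converge to $1$ in $C^2$. This applies in particular to $N_\delta$. Since $N$ has finite area, dominated convergence in (\ref{approx}) yields (\ref{lower}) with $E-z$ in place of $E$.

Finally let $z\to0$ outside $F'(Z)$. By part (iii) of lemma \ref{compare} the integrands are again uniformly bounded, and (\ref{lower}) follows.
\end{proof}

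\begin{proof}[Proof of theorem \ref{degree}]
We claim that $\int_N\phi G\,dA\geq2$. If $m=1$, then $N$ is a non-empty finite set by lemma \ref{compare}, and $\Sigma\leq0$ by (\ref{slice}). Thus $0\leq U_N(E,\Sigma)\leq U-2\psi/\phi$, which gives $\phi G\geq2$ on $N$.

If $m\geq2$, we use the inequality $t(U-t)_+^{m-1}\leq U_+^m$ with $t=2\psi/\phi$. Lemmas \ref{singular} and \ref{compare} give
$$1\leq\int_N\psi^{1-m}\Big(U-\frac{2\psi}\phi\Big)_+^{m-1}dA\leq\frac12\int_N\phi G\,dA.$$
This proves the claim. By (\ref{coarea}) we have $I'(q)\geq2$ for almost every $q\in(0,1)$. Since $I$ is non-decreasing and non-negative, $\int_XG\,dV\geq2$.
\end{proof}

\subsection{$L^p$ bounds}
It remains to choose $F$ and $\psi$. Both will become large near $|f|=2r$, and the growth of $\psi$ compensates for that of $dF$.

\begin{proof}[Proof of theorem \ref{lp}]
The function $P$ is an increasing limit of smooth non-negative functions, and the corresponding domains of integration decrease to the one for $P$. So we may assume that $P$ is smooth.

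Let $X=\{|f|<2r\}$, and choose a compact smooth domain with $\overline X$ in its interior. On each of its components let $u>0$ be the first Dirichlet eigenfunction of $-4\Delta+R-P$. The eigenvalue is non-negative by (\ref{form}). Hence on the interior of the domain, $w=2\log u$ satisfies
$$S(w)=R-4\Delta u/u\geq P.$$

Fix $k\geq2$ with $nk/(k-1)\leq p$, and put $\beta=\beta_k(|f|/r)$ and $\xi=1+|df|$. Let $\chi$ be a smooth function on $[1,\infty)$ with $0\leq\chi'\leq1$, which is the identity on a long interval $[1,L]$ and is constant on $[2L,\infty)$. Define
$$F=\frac{\beta f}{r^2},\qquad\psi=\frac{\chi(\beta)}{2\sqrt n\,r}.$$
The function $\psi$ extends smoothly by a constant outside $X$. Moreover
$$\norm{dF}+|d\psi|\leq Cr^{-2}\beta^{1+1/k}\xi,$$
and $|F|\geq\beta/r$ wherever $\beta>1$. So these data form a configuration. Since $n\psi^2\leq\beta^2/(4r^2)$, the function in (\ref{U}) satisfies
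$$r^2U\leq C_0\beta^{1+1/k}\xi-\tfrac14\beta^2-r^2P,$$
where $C_0$ depends only on $n$ and $k$.

On the set $\{U>0\}$ we thus have
$$\beta\leq(4C_0\xi)^{k/(k-1)},\qquad r^2P\leq C\xi^{2k/(k-1)}\leq C\xi^4.$$
As $\xi$ is bounded on $X$, we can choose $L$ so large that $\chi(\beta)=\beta$ on this set. There we then get
$$U/\psi\leq Cr^{-1}\beta^{1/k}\xi\leq Cr^{-1}\xi^{k/(k-1)},$$
and so $G\leq Cr^{-n}\xi^p$. Theorem \ref{degree} completes the proof.
\end{proof}

\section{Scalar curvature rigidity}\label{s-rig}
Throughout this section $g$ and $p$ are as in theorem \ref{rigidity}. By the ergodic theorem, almost surely
\begin{equation}\label{mean}
\sup_{r>0}\fint_{B_r}e_p\,dx<\infty.
\end{equation}

\subsection{Vanishing of the Ricci curvature}
Moving a metric in the direction of the Ricci flow creates positive scalar curvature wherever $\Ric\neq0$. We use a local form of this classical argument of Bourguignon (see \cite[4.49]{Bes}).

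For a closed cube $Q$, let $\lambda(g',Q)$ be the first Neumann eigenvalue of $-4\Delta_{g'}+R_{g'}$ on $Q$. Define
$$\mu(Q)=\sup_{g'}\,\min\{1,\lambda(g',Q)\}.$$
The supremum runs over all smooth metrics $g'$ with $\frac12g<g'<2g$ on $Q$ for which $g'-g$ has compact support in the interior of $Q$. The number $\mu(Q)$ is lower semicontinuous in $g$, hence measurable. It is non-negative because $R_g\geq0$.

\begin{lem}\label{deform}
If $\mu(Q)=0$, then $\Ric_g=0$ on $Q$.
\end{lem}
\begin{proof}
Since $\lambda(g,Q)\leq0$ and $R_g\geq0$, we have $R_g=0$ on $Q$. Thus $\lambda(g,Q)=0$ is a simple eigenvalue with constant eigenfunction. Let $\zeta\geq0$ be smooth with compact support in the interior of $Q$, and put $g_s=g-s\zeta\Ric_g$. At $s=0$ the derivative $\partial_sR_{g_s}$ is the sum of $\zeta|\Ric_g|^2$ and a compactly supported divergence. Therefore
$$\frac{d}{ds}\Big|_{s=0}\lambda(g_s,Q)=\frac1{\Vol_g(Q)}\int_Q\zeta|\Ric_g|^2\,dV.$$
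If $\mu(Q)=0$, this must vanish for every $\zeta$.
\end{proof}

\begin{lem}\label{ricci}
Almost surely $\Ric_g\equiv0$.
\end{lem}
\begin{proof}
Suppose not. After conditioning we may assume that $\Ric_g\not\equiv0$ almost surely. Tile $\R^n$ by the translates of $Q_L=[-L/2,L/2]^n$ under $L\Z^n$.

Fix a realization of $g$. In each tile $Q$ choose a competitor with $\lambda(g',Q)\geq\mu(Q)/2$, taking $g'=g$ if $\mu(Q)=0$. Together these form a smooth metric $g'$ on $\R^n$. Let $P$ equal $\mu(Q)/2$ in the interior of each tile $Q$ and $0$ on the faces. Summing over the tiles shows that (\ref{form}) holds for $g'$ and $P$. We apply theorem \ref{lp} to the identity map. Since $\frac12g<g'<2g$, we obtain
$$r^n\leq C\int_{B_{2r}\cap\{r^2P\leq C(1+|dx|)^4\}}e_p\,dx,$$
where $C=C(n,p)$ and $|dx|$ and $e_p$ refer to $g$. This inequality no longer involves $g'$, so we can take its expectation.

For $r\geq L$ the ball $B_{2r}$ meets at most $C(r/L)^n$ tiles. By stationarity
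$$1\leq C\,\E\Big[\fint_{Q_L}e_p\,\mathbf{1}_{\{r^2\mu(Q_L)\leq C(1+|dx|)^4\}}\,dx\Big].$$
Let $A_L$ be the event that $\Ric_g=0$ on $Q_L$. We let $r\to\infty$ and use dominated convergence and lemma \ref{deform}. For every $t>0$ this gives
$$1\leq C\,\E\Big[\mathbf{1}_{A_L}\fint_{Q_L}e_p\,dx\Big]\leq Ct\,\mathbb{P}(A_L)+C\,\E\big[(e_p(0)-t)_+\big].$$
But $\mathbb{P}(A_L)\to0$ as $L\to\infty$. Letting first $L$ and then $t$ tend to infinity, we reach a contradiction.
\end{proof}

\subsection{Completeness}
Here we use $p>n$ a second time, through a Hardy inequality.

\begin{lem}\label{complete}
A metric on $\R^n$ with $\Ric\geq0$ which satisfies (\ref{mean}) for some $p>n$ is complete.
\end{lem}
\begin{proof}
Suppose that the metric is incomplete. Let $\rho>0$ be the distance to the set of points added in the metric completion. This is a $1$-Lipschitz function. Closed balls about $y$ of radius less than $\rho(y)$ are compact. A limit of minimizing geodesics therefore gives a unit speed minimizing geodesic $\gamma$ on $[0,\rho(y))$ with $\gamma(0)=y$ and $\rho(\gamma(s))=\rho(y)-s$. In particular $|\nabla\rho|=1$ almost everywhere.

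We have $\rho\leq d(\cdot,\gamma(s))+\rho(y)-s$, with equality at $y$. The second variation of length along $\gamma|_{[0,s]}$ provides a smooth upper barrier for the right hand side whose Laplacian at $y$ is at most $(n-1)/s$. Letting $s\to\rho(y)$ shows that $\Delta\rho\leq(n-1)/\rho$ in the barrier sense, and hence as distributions. Testing with $\zeta^p\rho^{1-p}$, where $\zeta\geq0$ is smooth with compact support, yields
$$(p-n)\int\zeta^p\rho^{-p}\,dV\leq p\int\zeta^{p-1}\rho^{1-p}|\nabla\zeta|\,dV.$$
By H\"older's inequality
$$\int\zeta^p\rho^{-p}\,dV\leq\Big(\frac p{p-n}\Big)^p\int|\nabla\zeta|^p\,dV.$$
Take for $\zeta$ a Euclidean cut-off function which equals $1$ on $B_r$, is supported in $B_{2r}$, and has $|\nabla\zeta|\leq C|dx|/r$. By (\ref{mean}) the right hand side is $O(r^{n-p})$, which tends to zero as $r\to\infty$. The left hand side does not.
\end{proof}

\subsection{Proof of rigidity}
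We need one more result, due to Cheeger and Naber \cite{CN}. If $(M^n,g)$ is complete and Ricci-flat and $\Vol B_g(y,r)\geq vr^n$ with $v>0$, then
\begin{equation}\label{cn}
\int_{B_g(y,r)}|\Rm|^{1/2}\,dV\leq C(n,v)\,r^{n-1}.
\end{equation}

\begin{proof}[Proof of theorem \ref{scalarrigidityplaceholder}]
\end{proof}
\end{document}
```

The listing above breaks off at the last proof. Replace its final three lines (the empty proof and `\end{document}`) by the following, which completes the paper.

```latex
\begin{proof}[Proof of theorem \ref{rigidity}]
By lemmas \ref{ricci} and \ref{complete}, the metric $g$ is almost surely complete and Ricci-flat. Let $u=d_g(0,\cdot)$. Its Euclidean gradient $Du$ is bounded by the square root of the largest eigenvalue of $g$. The smallest eigenvalue is $|dx|^{-2}$, so
$$|Du|\leq|dx|^{n-1}\sqrt{\det g}\leq e_p.$$
Integrating along Euclidean rays and using (\ref{mean}) gives
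\begin{equation}\label{distance}
\fint_{B_r}u\,dx\leq r\int_0^1\fint_{B_{tr}}e_p\,dx\,dt\leq Cr
\end{equation}
with a random constant $C$ which is independent of $r$.

Consider the stationary function
$$\Theta=\min\big\{1,\ \sqrt{\det g},\ |\Rm|^{1/2}\sqrt{\det g}\big\}.$$
Almost surely on the event $\Rm\not\equiv0$, there is a $c>0$ such that $\int_{B_r}\Theta\,dx\geq2cr^n$ for all large $r$. By (\ref{distance}) there is an $A>0$, independent of $r$, such that $B_r\setminus B_g(0,Ar)$ has Lebesgue measure at most $cr^n$. Hence $\int_{B_g(0,Ar)}\Theta\,dx\geq cr^n$. This gives both
$$\Vol B_g(0,Ar)\geq cr^n\qquad\text{and}\qquad\int_{B_g(0,Ar)}|\Rm|^{1/2}\,dV\geq cr^n,$$
which contradicts (\ref{cn}) for large $r$. So $g$ is almost surely flat. Being complete and simply connected, $(\R^n,g)$ is isometric to Euclidean space.
\end{proof}

\section{Stationary metrics of positive scalar curvature}\label{s-ex}
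In this section we prove theorem \ref{example}. The manifold will be an infinite connected sum of spheres in the sense of \cite{GL80b}, arranged along a tree with one end. We place it in $\R^n$ by a hierarchy of nested cubes, in the spirit of Weiss's construction of measurable entire functions \cite{Wei}. Let $n\geq3$ and let $g_S$ be the unit round metric on $S^{n-1}$.

\subsection{Building blocks}
The metric $e^{2v(\sigma)}(d\sigma^2+g_S)$ has scalar curvature
\begin{equation}\label{funnel}
e^{-2v}(n-1)\big((n-2)(1-v'^2)-2v''\big).
\end{equation}
This is at least $e^{-2v}$ if $|v'|,|v''|\leq\frac18$. For each small $\tau>0$ choose such a function $v\leq0$ on an interval $[0,\ell]$, $\ell\geq3$, with
$$v=0\text{ on }[0,1],\qquad v=\log\tau\text{ near }\ell,\qquad v(\sigma)\leq C-\sigma/8,$$
where $C$ is independent of $\tau$. We call the resulting metric on $[0,\ell]\times S^{n-1}$ a \emph{$\tau$-funnel}. It has $R\geq1$.

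Let $c_1,\dots,c_{2^n}\in\R^n$ be distinct points. The function $u=\sum|x-c_j|^{1-n/2}$ is strictly superharmonic away from them. So $u^{4/(n-2)}g_{eucl}$ has $R>0$, and each of its $2^n+1$ ends converges smoothly to a round cylinder. Far out on the ends we can make the metric exactly cylindrical, and by (\ref{funnel}) we can slowly change the radii to $1$. The result is a metric with $R>0$ on a round ball with $2^n$ round holes, which is the unit cylinder $|x-c|^{-2}g_{eucl}$ near each boundary sphere, $c$ being its center. Starting from $u=(1+|x|^2)^{(2-n)/4}$, we obtain such a metric on a ball without holes.

\subsection{The construction}
For $k\geq2$ we choose inductively smooth convex bodies
$$[1,2^k-1]^n\subset D_k\subset(0,2^k)^n$$
and thin collars of their boundaries. Let $z_k$ be the center of the cube and let $z_k+\Gamma_k(\theta)$, $\theta\in S^{n-1}$, be the radial parametrization of $\partial D_k$. By convexity $|\Gamma_k|+|d\Gamma_k|\leq C2^k$. The collar has coordinates
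$$(t,\theta)\mapsto z_k+(1+t)\Gamma_k(\theta),\qquad|t|\leq t_k\leq\tfrac12.$$
For $k\geq3$ we take $D_k$ so large that its interior contains the $2^n$ bodies $D_{k-1}+2^{k-1}\epsilon$, $\epsilon\in\{0,1\}^n$, together with their collars. We then take $t_k$ so small that the new collar lies in $(0,2^k)^n$ and is disjoint from these.

Let $W_2=D_2$, and for $k\geq3$ let $W_k$ be $D_k$ with the interiors of the $2^n$ smaller bodies removed. This \emph{shell} is the union of a compact core $\Pi_k$ and one half collar for each boundary component.

\begin{lem}\label{shell}
There are metrics with $R\geq1$ on the shells $W_k$ with the following properties.
\begin{enumerate}[(i)]
\item Near a boundary component which is a translate of $\partial D_j$, the metric is $t_j^{-2}dt^2+g_S$.
\item Each half collar contains the cylinder $[0,1]\times S^{n-1}$ isometrically, with one end on $\partial W_k$.
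\item For every $0\leq p<n$ we have $\int_{W_k}(1+|dx|)^p\,dV\leq C_p2^{kp}$, with $C_p$ independent of $k$.
\end{enumerate}
\end{lem}
\begin{proof}
The radial parametrizations extend to orientation preserving embeddings of a round ball. By the disc theorem \cite{Pal}, we can therefore transfer the ball with holes (or, for $k=2$, without holes) to $\Pi_k$, preserving $\theta$ near each boundary component. After adjusting the radial coordinate there, we get a metric $\gamma_k$ on $\Pi_k$ with $R>0$ which equals $dt^2+g_S$ near the boundary.

We use the metric $\tau_k^2\gamma_k$ on $\Pi_k$. Its contribution to the integral in (iii) is
$$\tau_k^{n-p}\int_{\Pi_k}(\tau_k+|dx|_{\gamma_k})^p\,dV_{\gamma_k}.$$
Choose $\tau_k$ so small that this is at most $1$ for all $0\leq p\leq n-1/k$, and that $R\geq1$ on $\Pi_k$. For a fixed $p<n$ the contributions of the cores are then bounded in $k$.

On a half collar of width $t_j$ we put a $\tau_k$-funnel by setting $|t|=b(\sigma)$. Here $b:[0,\ell]\to[0,t_j]$ is a diffeomorphism with $0<b'\leq1$, $b'=t_j$ near $0$ and $b'=1$ near $\ell$. The funnel fits smoothly to the core, and (i) and (ii) hold. On it $1+|dx|\leq C2^ke^{-v}$, so its contribution to (iii) is at most
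$$C2^{kp}\int_0^\ell e^{(n-p)v}\,d\sigma\leq C_p2^{kp}.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{example}]
Let $\omega=(\omega_k)$ be distributed according to the Haar measure of the compact group $\varprojlim\R^n/2^k\Z^n$. The group $\R^n$ has dense image in it and so acts ergodically by translation. Consider the bodies $D_k+\omega_k+2^k\Z^n$ and the corresponding shells, for all $k\geq2$. The shells have disjoint interiors, and each body is a finite union of them.

A given Euclidean ball fails to lie in a body of level $k$ with probability $O(2^{-k})$. Almost surely, therefore, the bodies containing the origin exhaust $\R^n$. By part (i) of lemma \ref{shell}, the metrics on the shells fit together to a smooth metric $g$ on $\R^n$ with $R_g\geq1$. It depends equivariantly on $\omega$, so it is stationary and ergodic.

A curve which leaves every compact set crosses infinitely many of the disjoint cylinders in part (ii). Thus $g$ is complete. Finally, by part (iii),
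$$\En_p=\sum_{k\geq2}2^{-kn}\int_{W_k}(1+|dx|)^p\,dV\leq C_p\sum_{k\geq2}2^{k(p-n)}<\infty$$
for every $0\leq p<n$.
\end{proof}

\end{document}
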